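\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tq}{\tilde q}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hh}{\mathcal{H}^{\mathrm{hyp}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\allowdisplaybreaks

\begin{document}

\title{Recovering the Kashaev invariant from its Borel transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

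\begin{abstract}
We prove that the Kashaev invariant of every knot is a finite linear combination of Borel--Laplace sums of its own expansion at $q=1$, with weights that depend only on the modular dual root of unity. This gives, for all knots, a substitute for the median resummation formula conjectured by Costin and Garoufalidis. As applications, we show that the growth rate of the Kashaev invariant is the imaginary part of a singularity of the Borel transform, and that all analytic relations between such expansions come from rational ones.
\end{abstract}

\maketitle

\section{Introduction}

A guiding expectation in \'Ecalle's theory of resurgence \cite{e} is that a divergent perturbative series contains the exact quantity from which it came. In quantum topology, this means that the series of the trivial flat connection should produce the invariants at roots of unity by Borel--Laplace summation \cite{cg,g,gmp}. Formulas of this kind are known for Seifert fibered homology spheres \cite{am} and for families of torus knots \cite{cg,cfgow}, where the invariants are limits of partial theta series (see also \cite{hlss}). The purpose of this paper is to prove such a formula for every knot.

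We first fix notation. Write $\e(\tau)=e^{2\pi i\tau}$, $\zeta_N=\e(1/N)$, $\N=\Z_{\ge0}$ and $(a)_n=\prod_{j=0}^{n-1}(1-aq^j)$. An element of the Habiro ring $\cH=\varprojlim\Z[q]/((q)_n)$ has a Taylor series at each root of unity. By \cite{h1}, it is determined by its values at all roots of unity, and also by its Taylor series at $q=1$. The second statement extends to $\cH_\C:=\cH\otimes_{\Z[q]}\C(q)$. The Kashaev invariant of a knot $K$ is the element $\Phi_K\in\cH$ that agrees with the normalized colored Jones polynomial $J_N(K;q)$ at the primitive $N$th roots of unity \cite{hl}.

For $\Phi\in\cH$, define its perturbative series and Borel transform by
\[
F(x)=\Phi(e^{-1/x})=\sum_{n\ge0}a_nx^{-n},\qquad G(p)=\sum_{n\ge1}a_n\frac{p^{n-1}}{(n-1)!}.
\]
If $G$ continues along a path $\gamma$ from $0$ to $\infty$ with at most exponential growth, put
\[
S_\gamma(x)=a_0+\int_\gamma e^{-px}G(p)\,dp .
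\]
In \cite{cfgow}, the median sum $S^{\rm med}$ is the mean of the sums along the two sides of $\R_{>0}$. The following is due to Costin and Garoufalidis \cite{cg}.

\begin{conjecture}\label{conj}
Let $\Phi=\Phi_K$. Then $G$ is endlessly continuable, $S^{\rm med}$ is analytic for $\Re(x)>0$, and for $0\ne\alpha\in\Q$ its radial limit at $-1/(2\pi i\alpha)$ is $\Phi_K(\e(\alpha))$.
\end{conjecture}

After the case of the trefoil \cite{cg}, Crew, Fantini, Goswami, Osburn and Wheeler \cite{cfgow} proved this for $T(2,2u+1)$ and $T(3,2^k)$, and asked what happens for satellite and hyperbolic knots. Their method needs a strange identity in the sense of Zagier \cite{z}. For hyperbolic knots, the numerical work of Garoufalidis, Gu, Mari\~no and Wheeler \cite{ggmw} shows singularities off the real axis. They conjecture a formula for $\Phi_K(\zeta_N)$ in which $F$ is accompanied by the series of all the other flat connections. Resurgence of those other series was proved for $4_1$ and $5_2$ by Fantini and Wheeler \cite{fw}. A different, $q$-deformed resummation is studied for some simple knots in \cite{kmm}.

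Our main result says that $F$ alone always suffices, once the median is replaced by a weighted sum over finitely many paths. Call a path from $0$ \emph{descending} if it ends with a vertical ray going down.

\begin{theorem}\label{main}
Let $K$ be any knot. Let $\Phi$ be $\Phi_K$, or Habiro's unified WRT invariant \cite{h2} of the homology sphere obtained by $\pm1$ surgery on $K$.
\begin{itemize}
\item[(1)] There is a finite union $\mathcal N$ of cosets of $4\pi^2\Z$ such that $G$ continues along every path that avoids $\mathcal N$ after leaving $0$. It has at most exponential growth along the descending ones.
\item[(2)] There are descending paths $\gamma_1,\dots,\gamma_s$ and elements $c_1,\dots,c_s\in\cH_\C$, with no pole at any root of unity, such that
\begin{equation}\label{formula}
\Phi(\e(\alpha))=\sum_{j=1}^s c_j\bigl(\e(-1/\alpha)\bigr)\,S_{\gamma_j}\Bigl(-\frac1{2\pi i\alpha}\Bigr)
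\end{equation}
for all sufficiently small rational $\alpha>0$. The two sides agree to infinite order at each such $\alpha$. In particular,
\[
\Phi(\zeta_N)=\sum_{j=1}^s c_j(1)\,S_{\gamma_j}\Bigl(\frac{iN}{2\pi}\Bigr)\qquad\text{for all large }N.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The point of the theorem is part (2), for which part (1) is a prerequisite. The formula extends to all rational $\alpha>0$ by meromorphic continuation of the $S_{\gamma_j}$, and to $\alpha<0$ by complex conjugation. For the trefoil, the median differs from a lateral sum by a Hankel integral around $\pi^2/6$ times a partial theta series in $\e(-1/\alpha)$. The strange identity turns that series into an element of $\cH_\C$, so the formula of \cite{cg,cfgow} has the shape \eqref{formula} with $s=2$. We do not assert Conjecture~\ref{conj} in its literal form: our paths and weights depend on $K$.
\end{remark}

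The proof applies to a class of $q$-series. A \emph{Gaussian} on $\Z^c$ is a function
\[
\mathsf g(n)=\pm(-1)^{\delta\cdot n}q^{(n\cdot An+\delta\cdot n)/2+k\cdot n+j},
\]
where $A$ is a symmetric integer matrix with diagonal $\delta$, $k\in\Z^c$ and $j\in\Z$. Gaussians are stable under products and integral affine substitutions. Let $\Hh\subset\cH_\C$ be the $\C(q)$-span of the series
\begin{equation}\label{special}
\sum_{n\in\N^c}\mathsf g(n)\prod_{i=1}^c\frac{(q^{a_i(n)})_{n_i}}{(q)_{n_i}}\;
\mathcal L\Bigl(\prod_{i=1}^c(t_iq^{b_i(n)})_{n_i}\Bigr).
\end{equation}
Here $a_i,b_i$ are integral affine forms, and $\mathcal L$ is the linear map $t^l\mapsto q^{l\cdot Bl}$ for a symmetric integer matrix $B$. The space $\Hh$ is a ring, and it contains the invariants in Theorem~\ref{main} (Lemma~\ref{knots}).

We have two applications. The first concerns relations between perturbative series.

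\begin{theorem}\label{main2}
If elements of $\Hh$ are linearly (respectively, algebraically) independent over $\C(q)$, then their expansions at $q=1$ are linearly (respectively, algebraically) independent over the field of convergent Laurent series.
\end{theorem}

The second compares the perturbative and non-perturbative generating series of \cite{g}.

\begin{corollary}\label{cor}
Let $\Phi$ be as in Theorem~\ref{main}. Every singularity of $\sum_N\Phi(\zeta_N)z^N$ on its circle of convergence is $e^{ip/2\pi}$, where $p$ is $0$ or a singularity of some branch of $G$. In particular, if a hyperbolic knot $K$ satisfies the volume conjecture, then the Borel transform attached to $\Phi_K$ has a singularity with $\Im(p)=\operatorname{Vol}(S^3\setminus K)$.
\end{corollary}

These results follow from a modularity theorem and a rigidity theorem. Put $q=\e(\tau)$, $\tq=\e(-1/\tau)$, $\C_+=\C\setminus\R_{\le0}$ and $\C_-=\C\setminus\R_{\ge0}$. A \emph{period cocycle} is a holomorphic map $w:\C_+\to\mathrm{GL}_r(\C)$ such that
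\begin{equation}\label{three}
w(\tau)=w\Bigl(\frac{\tau}{1+\tau}\Bigr)w(\tau+1),\qquad
\|w(\tau)^{\pm1}\|\le e^{C(|\tau|+1/|\tau|)}\quad\text{for }\Re(\tau)\ge0 .
\end{equation}

\begin{theorem}\label{modular}
Given finitely many elements of $\Hh$, there are a period cocycle $w$ and a vector $\Psi\in(\Hh)^r$ with the following properties. The given elements are $\C(q)$-combinations of the entries of $\Psi$, these entries have no poles at roots of unity, and
\begin{equation}\label{equivariance}
\Psi(\tq)=w(\tau)\Psi(q)\quad\text{in }\C[[\tau-\alpha]]^r\text{ for every rational }\alpha>0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{rigid}
Let $w$ be a period cocycle and let $\mathbf A,\mathbf B$ be subspaces of $\C(q)^r$. Suppose that
\[
V(\tau):=w(\tau)^{-1}\mathbf A(\tq)=w(-1/\tau)\mathbf B(\tq)
\]
on both components of $\C\setminus\R$. Then $V$ is defined over the field generated by $\tau$ and the functions $e^{\beta\tau}$, $e^{\beta/\tau}$, $\beta\in\C$.
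\end{theorem}

Cocycles as in Theorem~\ref{modular} were discovered by Garoufalidis and Zagier \cite{gz}, and Garoufalidis and Wheeler \cite{gw} predicted them for all proper $q$-hypergeometric sums. The idea of building them from state integrals and descendants comes from those papers and from \cite{ggmw,gk}. Here we also need the cocycle to have no poles at all. The periodic matrix used to prove Theorem~\ref{rigid} is a multiplicative analogue of the periodic function of Lewis and Zagier \cite{lz}.

The paper has four further sections. Theorem~\ref{modular} is proved in Section~\ref{s2} and Theorem~\ref{rigid} in Section~\ref{s3}. In Section~\ref{s4}, we combine them with a $p$-adic argument to obtain Theorems~\ref{main} and~\ref{main2} and Corollary~\ref{cor}. Section~\ref{s5} lists some open questions.

\section{Proof of Theorem \ref{modular}}\label{s2}

\subsection{Reduction to Nahm series}

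\begin{lemma}\label{terms}
The $n$th term of \eqref{special} lies in $\Z[q^{\pm1}]$. Its exponents are $O(1+|n|^2)$ and its coefficients are $O(C^{|n|})$. At a root of unity of order $N$, it vanishes to order at least $\frac12\lfloor\max_i n_i/N\rfloor$. Hence \eqref{special} converges in $\cH$, and its expansion at $q=1$ is Gevrey-$1$.
\end{lemma}

\begin{proof}
Up to a signed monomial, each quotient is a $q$-binomial coefficient. This gives the first two claims. Put $q=\zeta e^h$ with $\zeta$ of order $N$. Then $(t_iq^b)_n$ lies in the $\lfloor n/N\rfloor$th power of the ideal $(h,t_i^N-1)$. Also $\mathcal L(t^l(t_i^N-1)^j)$ is a multiple of a $j$th finite difference of $e^{h\,l\cdot Bl}$, so it is $O(h^{j/2})$. Finally, for $\zeta=1$, only terms with $|n|=O(k)$ contribute to the coefficient of $h^k$, and they are $O(C^k)$ on $|h|=1/k$. Cauchy's estimate gives the Gevrey bound, as in \cite{gl}.
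\end{proof}

\begin{lemma}\label{knots}
The invariants in Theorem~\ref{main} belong to $\Hh$.
\end{lemma}

\begin{proof}
We use the $R$-matrix state sum \cite{km}. Put $v=q^{1/2}$ and $[n]=(v^n-v^{-n})/(v-v^{-1})$. The $N$-dimensional module has basis $e_0,\dots,e_{N-1}$, with $He_i=(N-1-2i)e_i$, $Ee_i=[i]e_{i-1}$ and $Fe_j=[N-1-j]e_{j+1}$. The $R$-matrix is
\[
v^{H\otimes H/2}\sum_n v^{n(n-1)/2}\frac{(v-v^{-1})^n}{[n]!}E^n\otimes F^n .
\]
The $n$th summand sends $e_i\otimes e_j$ to $e_{i-n}\otimes e_{j+n}$ with coefficient
\[
v^{(N-1)n-n(i+j-n)}\,\frac{(q^{i-n+1})_n\,(q^{j+1-N})_n}{(q)_n}.
\]
At a negative crossing there is an extra factor $(-1)^nq^{-n(n-1)/2}$. The Cartan factor, corrected for framing, is $v^{\mp(N-1)(i+j+1)}$ times $q$ to the power $\pm$(a product of two labels). A closed strand with label $i$ contributes $(v^{N-1}q^{-i})^{\pm1}$.

Write $K$ as the closure of a braid with $c$ crossings and $s$ strands, and leave one strand open with label $0$. Following the knot expresses all labels as integral linear forms in the jumps $n\in\N^c$. If a label leaves $[0,N-1]$, then the factor at the first place where this happens is zero. So we may sum over all of $\N^c$.

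The square roots of $q$ cancel, for three reasons. First, $c+s-1$ is even. Second, $2n(i-j-n)$ is the decrease in the sum of the squares of the labels at a crossing, so $\sum n(i+j-n)=2\sum nj$. Third, $\pm(i-n-j)$ is the change in $\sum(\text{position})(\text{label})$, so the form $\sum(i+j-n)$ has even coefficients. Therefore
\[
J_N(K;q)=\sum_{n\in\N^c}\mathsf g(n)\,q^{N\ell(n)}\prod_{i=1}^c\frac{(q^{a_i(n)})_{n_i}(q^{b_i(n)-N})_{n_i}}{(q)_{n_i}}
\]
with $\ell$ an integral affine form. Setting $q^N=1$ gives $\Phi_K$ in the form \eqref{special} with $B=0$.

In the surgery formula, completing the square in the Gauss sum over $N$ replaces $q^{Nl}$ by $q^{\mp l^2}$; this is the Laplace transform of \cite{bbl}. Thus $2(1-q^{\mp1})$ times the WRT invariant is the image of $(1-q^N)(1-q^{-N})J_N(K;q)$ under this substitution. That image is a combination of series \eqref{special}.
\end{proof}

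By taking direct sums, it is enough to prove Theorem~\ref{modular} for a single series $\Phi$ of the form \eqref{special}. We put it in quiver form, in the spirit of \cite{krss}. Three applications of the $q$-binomial theorem give
\begin{equation}\label{four}
\frac{(u)_n(u')_n}{(q)_n}=\sum_{m_1+\dots+m_4=n}
\frac{(-u)^{m_2+m_4}(-u')^{m_3+m_4}q^{\binom{m_2+m_4}2+\binom{m_3+m_4}2+m_2m_3}}{(q)_{m_1}(q)_{m_2}(q)_{m_3}(q)_{m_4}} .
\end{equation}
(Fix $l=m_3+m_4$, and sum over $m_2$, then $m_4$, then $l$.) Apply this for each $i$ and put $d=4c$. Up to a constant factor $\pm q^j$, the summand of $\Phi$ becomes $T(m)q^{k_0\cdot m}$ for some $k_0\in\Z^d$, where
\[
T(m)=\frac{(-1)^{\delta\cdot m}q^{(m\cdot Am+\delta\cdot m)/2}}{(q)_{m_1}\cdots(q)_{m_d}} .
\]
Here $A$ is a symmetric integer matrix with diagonal $\delta$, and $T=0$ outside $\N^d$. Define
\[
Z_k(Y;q)=\sum_mT(m)q^{k\cdot m}Y^m\qquad(k\in\Z^d).
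\]
Let $M$ be the span of the $Z_k$ over $\cA=\C[Y_1^{\pm1},\dots,Y_d^{\pm1},q^{\pm1}]$, and let $\fm=(Y_1-1,\dots,Y_d-1)$. We write $\epsilon_i$ for the unit vectors of $\Z^d$.

The module $M$ has finite rank. Indeed, for $|k|,|l|\le n$, the coefficient of $Y^m$ in $Y^lZ_k$ is one fixed function of $m$ times a Laurent polynomial of degree $O(n)$ in the $q^{m_i}$. So these series span a $\C(q)$-space of dimension $O(n^d)$.

Let $\chi_i\in\Z^d$ equal $(1,-1,-1,1)$ in the $i$th group of four variables and $0$ elsewhere. The \emph{charges} of $k$ are the numbers $(k-k_0)\cdot\chi_i$. Call $k$ \emph{natural} if all its charges are non-negative. Let $M^\natural\subset M_\fm$ be the $\cA_\fm$-span of the $Z_k$ with $k$ natural.

\begin{lemma}\label{natural}
For natural $k$, the series $Z_k(t,\dots,t;q)$ is a $\Z[t,q^{\pm1}]$-combination of series \eqref{special} with $t^{|n|}$ inserted. Hence setting $t=1$ defines a $\C(q)$-linear map $\lambda:M^\natural/\fm M^\natural\to\Hh$ whose image contains $\Phi$. For any $C$, the module $M^\natural$ is generated by those $Z_k$ whose charges all exceed $\max(C,0)$.
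\end{lemma}

\begin{proof}
If all charges vanish, the first claim follows from \eqref{four}, since only $\mathsf g$, $a_i$ and $b_i$ change. Let $j$ be the fourth index of a group. Shifting $m_j$ shows that $Z_{k+\epsilon_j}-Z_k$ is a signed power of $q$ times $Y_jZ_{k+A\epsilon_j}$. As $A\epsilon_j\cdot\chi_i=0$ for all $i$, this reduces positive charges to zero.

Next let $\kappa\ge0$ be the $i$th charge of $k$, and number the variables of that group as in \eqref{four}. Shifting $m$ by $\chi_i$ gives
\[
\sum_mT(m)q^{k\cdot m}Y^m\bigl[(1-q^{m_1})(1-q^{m_4})-q^{\kappa+1}Y^{\chi_i}(1-q^{-m_2})(1-q^{-m_3})\bigr]=0 .
\]
This expresses $(1-q^{\kappa+1}Y^{\chi_i})Z_k$ through series with larger $i$th charge and the same other charges. The factor is a unit of $\cA_\fm$.
\end{proof}

\subsection{A reciprocity law}
Put $Y=\e(y)$, so that $\cA$ consists of functions of $(y,\tau)\in\C^d\times\C$. We extend the scalars of $M$ to meromorphic functions. For a point $P$, let $\cO_PM$ be the span of $M$ over the holomorphic germs at $P$. For $k,l\in\Z^d$, let $\vartheta_{k,l}$ act on coefficients by $y\mapsto y+k\tau+l$ and on generators by $Z_j\mapsto Z_{j+k}$. Put
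\[
S_\pm(y,\tau)=(\pm y/\tau,-1/\tau)\quad(\tau\in\C_\pm),\qquad \tilde Y=\e(y/\tau),\qquad b=\sqrt\tau .
\]
As $B\to\infty$, the following sets exhaust $\C^d\times\C_+$:
\[
\Omega_B=\{(y,\tau):|\tau|>1/B,\ |\arg\tau|<\pi-1/B,\ |\Re(y/b)|<B|b|\}.
\]

\begin{proposition}\label{recip}
There are maps $S_\pm^*$ on $M$ with meromorphic coefficients, semilinear over $S_\pm$, with the following properties.
\begin{itemize}
\item[(a)] $\vartheta_{k,l}S_+^*=S_+^*\vartheta_{-l,k}$.
\item[(b)] For $a\in M$ and any $B$, on $\Omega_B$ we have a finite expression $S_+^*a=\sum_lw_lZ_l$, with $w_l$ holomorphic and $O(e^{C(|\tau|+|y|)})$.
\item[(c)] For $\alpha>0$ there is a constant $C_\alpha$ as follows. For each $k$, near the set where $|\Re(y)|\le1$ and $\tau$ is real and close to $\alpha$, the element $S_+^*Z_k$ is a holomorphic combination of the $Z_l$ with $|l-k/\alpha|\le C_\alpha$.
\item[(d)] If $\tau>0$ is a quadratic irrational and all $\Im(y_i)$ are large, then $a(\tilde Y;\tq)=\sum_lw_l(y,\tau)Z_l(Y;q)$ as an identity of convergent series.
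\item[(e)] $S_+^*$ and $S_-^*$ are mutually inverse, and $S_+^*(\cO_{S_+P}M)=\cO_PM$. Moreover, $S_+^*$ at $(y,\tau)$ is the composite of $S_+^*$ at $(y,\tau+1)$ and $S_+^*$ at $(\frac y{1+\tau},\frac\tau{1+\tau})$.
\end{itemize}
The map $S_-^*$ is obtained from $S_+^*$ by complex conjugation and $(y,\tau)\mapsto(-\bar y,-\bar\tau)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the integrand.} Faddeev's function $\Phi_b$ (see \cite[Appendix A]{ak}) satisfies
\[
\log\Phi_b(v)=\int_{\R+i0}\frac{e^{-2ivt}}{4\sinh(bt)\sinh(t/b)}\frac{dt}t,\qquad
\Phi_b(v)\Phi_b(-v)=e^{\pi iv^2+\pi i(\tau+1/\tau)/12}.
\]
Put $\varphi(z)=\Phi_b\bigl(i(z+\frac{\tau-1}2)/b\bigr)^{-1}$. Its poles are $-\tau-\N\tau-\N$ and its zeros are $1+\N\tau+\N$. We have $\varphi(0)=\sqrt{\tau/i}\;\e\bigl((\tau+1/\tau)/24\bigr)$ and
\[
\varphi(z+\tau)=(1-q\,\e(z))\varphi(z),\qquad \varphi(z-1)=\frac{\varphi(z)}{1-\tq\,\e(z/\tau)} .
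\]
Define
\[
f(z)=\e\Bigl(-\frac{z\cdot Az+(\tau-1)\delta\cdot z+2y\cdot z}{2\tau}\Bigr)\prod_{i=1}^d\varphi(z_i),\qquad
\psi_0(m,z)=T(m)Y^mf(z).
\]
Let $\tilde T$ be $T$ with $q$ replaced by $\tq$. As a rational function of $\e(z/\tau)$, the ratio $f(z-\epsilon_i)/f(z)$ coincides with $\tilde Y_i\tilde T(m+\epsilon_i)/\tilde T(m)$ as a rational function of $\tq^{\,m}$.

Let $\mathcal C_j$ be the line $z=\frac12+(j-\frac12)\tau+ibv$, $v\in\R$. For fixed $j\ge0$, uniformly on $\Omega_B$,
\begin{equation}\label{est}
|\varphi(z)|\le\exp(C|b|^2+C|b||v|)\qquad(z\in\mathcal C_j).
\end{equation}
For $j=0$ we have $\varphi(z)=\Phi_b(-v)^{-1}$. Integrating at height $\varepsilon/|b|$ gives $\log\Phi_b(v)=O(|b|^2)$ for $v\le0$, and the inversion formula handles $v\ge0$. The difference equation then gives $j>0$. The exponential factor in $f$ obeys the same bound on products of such lines, because $(ibv)^2/\tau$ is real, up to a factor $e^{C|y|}$.

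\emph{Step 2: a cycle.} On functions of $(m,z)$, let $\sigma_i$ be the shift $(m,z)\mapsto(m+\epsilon_i,z+\tau\epsilon_i)$, and let $\mu_i$ be multiplication by $\e(z_i)q^{-m_i}$. These $2d$ operators commute. Put $s_i=\mu^{-A\epsilon_i}\sigma_i^{-1}$ and $\beta_i=q^{m_i}/(1-\e(z_i))$. Then
\begin{equation}\label{local}
s_i\psi_0=\frac{1-q^{m_i}}{1-\e(z_i)}\psi_0,\qquad\text{so}\qquad(s_i-1)\psi_0=(\mu_i-1)\beta_i\psi_0 .
\end{equation}
In a Koszul complex, write $[g]$ for the generator with boundary $g-1$. Since $s_i$ commutes with $\beta_j$ for $j\ne i$, equation \eqref{local} shows that
\[
\bigwedge_{i=1}^d\bigl([s_i]-\beta_i[\mu_i]\bigr)\psi_0
\]
is a $d$-cycle for the operators $s_i-1,\mu_i-1$. We can write $s_i-1=-\sigma_i^{-1}(\sigma_i-1)+\sum_jR_{ij}(\mu_j-1)$ with $R_{ij}\in\Z[\sigma^{\pm1},\mu^{\pm1}]$. The resulting chain map takes our cycle to a cycle $\mathbf c$ for the operators $\sigma_i-1,\mu_i-1$. Its $[\sigma_1]\wedge\dots\wedge[\sigma_d]$ component is $(-1)^d\sigma_1^{-1}\cdots\sigma_d^{-1}\psi_0$. Every component is a $\Z[\sigma^{\pm1},\mu^{\pm1}]$-combination of the functions $\psi_0\prod_{i\in I}\beta_i$. Note that $\varphi(z)/(1-\e(z))=\varphi(z-\tau)$, so \eqref{est} applies to them.

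\emph{Step 3: a cocycle.} We work in one pair of variables and omit the index. Fix $\mathcal C=\mathcal C_j$, with $j$ so large that all poles of the components of $\mathbf c$ lie well to its left. Put
\[
\rho(z)=\int_{-\infty}^{z/(ib)}e^{-\pi t^2}dt,\qquad Q(z,\mu)=\rho(z)\mu^H+(1-\rho(z))\mu^{-H},
\]
so that $Q(z,1)=1$. Define a $1$-cochain $I$ by
\[
I(\psi[\sigma])=\sum_m\int_{\mathcal C}\psi\,\frac{Q(z-\tau,\mu)-Q(z,\mu)}{\mu-1}\,dz,\qquad
I(\psi[\mu])=\sum_m\int_{\mathcal C}\psi\,Q(z,\mu)\,dz .
\]
By Cauchy's theorem, $I$ is a cocycle. Both kernels are Laurent polynomials in $q^m$. Hence, after taking the tensor product over all variables, the sums over $m$ can be read formally as elements of $M$. This gives a finite expression
\begin{equation}\label{Lambda}
\Lambda:=\varphi(0)^{-d}\langle I^{\otimes d},\mathbf c\rangle=\sum_lw_l(y,\tau)Z_l .
\end{equation}
On $\mathcal C$ we have $|\e(z)|=\exp(O(|b|^2)-2\pi v\Re b)$. Also $\rho$ for $v<0$, and $1-\rho$ for $v>0$, are $O(\exp(C|b|^2-v^2))$. So if the integer $H$ is large in terms of $B$, then \eqref{est} shows that the $w_l$ are holomorphic and $O(e^{C(|\tau|+|y|)})$ on $\Omega_B$.

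Moving $\mathcal C$ to the right does not change $I$. Replacing $Q$ by another kernel $Q'$ with $Q'(z,1)=1$ and enough decay changes $I$ by the coboundary of $\psi\mapsto\sum_m\int\psi\,(Q'-Q)/(\mu-1)\,dz$. Thus $\Lambda$ is independent of $j$ and $H$, and is unchanged if $\rho$ is translated. In particular it is defined on all of $\C^d\times\C_+$. Moreover
\begin{equation}\label{inv}
\vartheta_{k,0}\Lambda=\Lambda,
\end{equation}
because $\vartheta_{k,0}$ multiplies $\mathbf c$ by $\mu^{-k}$, which acts trivially on Koszul homology.

\emph{Step 4: evaluation.} Let $\tau$ and $y$ be as in (d). As $\tau$ is badly approximable, $|(q)_m|\ge C^{-m}$ and $1/(\mu-1)=O(1+|m|)$ on $\mathcal C$. So all the sums converge absolutely, including
\[
J(\psi)=\sum_m\int_{\mathcal C}\psi\,\frac{Q(z,\mu)}{\mu-1}\,dz .
\]
By the residue theorem, the coboundary of $J$ is $I+R$. Here $R(\psi[\mu])=0$, and $R(\psi[\sigma])=\sum\psi(m,m\tau-n)$, summed over the integer pairs for which $m\tau-n$ lies between $\mathcal C$ and $\mathcal C+\tau$. Each $n$ occurs exactly once. Hence $I^{\otimes d}$ is cohomologous to $(-1)^dR^{\otimes d}$.

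By \eqref{local} and Step 1, at each such point $\psi_0(m,m\tau-n)=\varphi(0)^d\tilde T(n)\tilde Y^n$. (If $n_i<0$, then either $m_i<0$ or $\varphi(m_i\tau-n_i)=0$, and both sides vanish.) The same holds for $\sigma_1^{-1}\cdots\sigma_d^{-1}\psi_0$. Therefore the value of \eqref{Lambda} is $Z_0(\tilde Y;\tq)$.

\emph{Step 5: the map.} Define $S_+^*Z_k=\vartheta_{0,-k}\Lambda$. This is the pairing \eqref{Lambda} with $f$ replaced by $f_k(z)=f(z)\e(k\cdot z/\tau)$. Suppose $\sum c_{k,l}(q)Y^lZ_k=0$. By the comparison of ratios in Step 1, $\sum c_{k,l}(\tq)\tilde Y^lf_k(z+l)=0$. The pairing is linear in $f$. It is unchanged by $z\mapsto z+l$, which only translates $\mathcal C$ and $\rho$. So $S_+^*$ is well defined, and (a), (b), (d) follow. For (c), use \eqref{inv} to write $S_+^*Z_k=\vartheta_{l,-k}\Lambda$, with $l$ a lattice point nearest to $k/\alpha$. The argument $y+l\tau-k$ then stays in a fixed $\Omega_B$.

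For (e), take a composite of the maps $S_\pm$ and $\tau\mapsto\tau\pm1$ that is the identity for $\tau$ in some real interval. Let $\Theta(y,\tau)$ be the matrix of the induced map, in a basis $\mathbf Z$ of $M\otimes\operatorname{Frac}\cA$ chosen among the $Z_k$. By (a), $\Theta$ is $\Z^d$-periodic in $y$. By (b), for fixed real $\tau$ and after clearing a denominator in $\Z[Y,q]$, it is holomorphic with exponential growth in $\Im(y)$. Take $\tau$ to be a quadratic irrational, so that $q$ is transcendental by the Gelfond--Schneider theorem. Then $\Theta$ is rational in $Y$, and the entries of $\mathbf Z$ remain independent over $\C(Y)$. Since (d) gives $\Theta\mathbf Z=\mathbf Z$, we get $\Theta=1$. By density and analytic continuation, this proves both relations in (e). The equality of the spans follows from (b) for $S_+^*$ and for $S_-^*$.
\end{proof}

\subsection{Removing the poles}
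The module $M$ need not be finitely generated, and in a given basis $S_+^*$ may have poles. We now deal with this. A \emph{rational hyperplane} is a set $\nu\cdot y=\kappa\tau+\kappa'$, with $\nu\in\Z^d$ primitive and $\kappa,\kappa'\in\Q$. It is \emph{slanted} if $\kappa\ne0$, and we then choose signs so that $\kappa>0$.

\begin{lemma}\label{ax}
Let $\fd$ be an irreducible hypersurface germ on which $\tau$ is not constant. If $(Y,q)$ and $(\tilde Y,\tq)$ each satisfy a polynomial relation on $\fd$, then $\fd$ is a germ of a rational hyperplane.
\end{lemma}

\begin{proof}
Ax's theorem \cite{ax} states that if functions $g_1,\dots,g_n$ are linearly independent over $\Q$ modulo constants, then $\C(g_i,e^{g_i})$ has transcendence degree at least $n$ plus the rank of their Jacobian. Consider the $2d+2$ functions $y_i,\tau,y_i/\tau,1/\tau$ on $\fd$, whose Jacobian has rank $d$. With their images under $\e$, they generate a field of transcendence degree at most $3d+1$. So they satisfy a rational linear relation modulo constants. Then $(y,\tau)$ is algebraically dependent, the bound drops to $3d$, and there is a second relation.

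After multiplication by $\tau$, the relations read $(a\tau+a')\cdot y+u\tau^2+c\tau+u'=0$, with $a,a',u,u'$ rational. Both are multiples of the irreducible equation $h$ of $\fd$, by independent polynomials in $\tau$ of degree at most one. So they span $\langle h,\tau h\rangle$, and $h=\nu\cdot y-\kappa\tau-\kappa'$. The conditions $a=0$ and $a'=0$ cut out the lines $\langle h\rangle$ and $\langle\tau h\rangle$. Hence $(\nu,\kappa')$ and $(\nu,\kappa)$ are proportional to rational vectors.
\end{proof}

\begin{proposition}\label{lattice}
There is a finitely generated submodule $N\subset M$ such that $N_\fm=M_\fm$ and $S_+^*(\cO_{S_+P}N)=\cO_PN$ for all $P=(0,\tau)$ with $\tau\in\C_+$.
\end{proposition}

\begin{proof}
Choose the basis $\mathbf Z$ to contain $Z_0$. Let $L_k$ be the $\cA$-span of $\vartheta_{k,0}\mathbf Z$, and put $L=L_0$. Then $M=\sum_kL_k$. Choose $0\neq D\in\cA$ with $DL_{\pm\epsilon_i}\subset L$ and $DL\subset L_{\pm\epsilon_i}$. A subscript $\fd$ will denote the span over the local ring along a hypersurface germ $\fd$. Thus $(L_k)_\fd=(L_{k\pm\epsilon_i})_\fd$ unless $D(q^kY,q)$ vanishes on $\fd$.

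Let $W$ be the matrix of $S_+^*$. By Proposition~\ref{recip}(b), there is $0\ne D_1\in\cA$ such that $D_1W$ is holomorphic near all points $(0,\tau)$ with $\Re(\tau)\ge1$. We examine the irreducible germs $\fd$ at points $(0,\tau_0)$.

\emph{Case 1: $\fd$ is not a rational hyperplane.} We claim that $M_\fd\subset D_1^{-1}L_\fd$. If no $D(q^kY,q)$ vanishes on $\fd$, then $M_\fd=L_\fd$. Otherwise, translate $\tau_0$ by a large positive integer, which does not affect the claim. Then no $D(q^kY,q)$ vanishes on $S_+\fd$. When $\tau$ is not constant on $\fd$, this is Lemma~\ref{ax}. When it is constant, this holds because $D(\,\cdot\,,q)\equiv0$ for only finitely many $q$. So $M$ and $L$ agree along $S_+\fd$, and Proposition~\ref{recip}(e) proves the claim.

\emph{Case 2: $\fd$ is a rational hyperplane $(\nu,\kappa,\kappa')$.} Here $D(q^kY,q)$ vanishes on $\fd$ exactly when $D$ vanishes on $(\nu,\kappa+\nu\cdot k,\kappa')$. With the last entry taken modulo $1$, only finitely many triples have this property. Therefore $(L_k)_\fd$ is a fixed lattice $L_\fd^+$ when $\nu\cdot k$ is large. From any $k$, we can reach this range by unit steps that increase $\nu\cdot k$. Only a bounded number of the steps change the lattice, each by a bounded amount. So $M_\fd$ is finitely generated. Also, $M_\fd=L_\fd$ for all but finitely many $\nu$. Finally, since $\kappa>0$, the slanted hyperplanes with $L_\fd^+\ne L_\fd$ lie over finitely many prime divisors of $\cA$.

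Now let $\fd$ be slanted and $\tau_0\in\C_+$. Then $\tau_0>0$ and $\kappa'<0$, so $S_+\fd$ is the slanted hyperplane $(\nu,-\kappa',\kappa)$, with the same $\nu$. We claim that
\begin{equation}\label{plus}
S_+^*(L^+_{S_+\fd})=L_\fd^+ .
\end{equation}
By Proposition~\ref{recip}(a), the matrix of $S_+^*$ from $L_l$ to $L_k$ is $W(y+k\tau-l,\tau)$. Take $\nu\cdot k$ large, and then $\nu\cdot l$ much larger. The translated hyperplane $(\nu,\kappa+\nu\cdot k,\kappa'-\nu\cdot l)$ meets $y=0$ at some $\tau\ge1$, and $D_1$ does not vanish on it. Its intersection with $\C^d\times\C_+$ is irreducible, so $W$ has no pole along it. This gives one inclusion in \eqref{plus}. The same argument for $S_-^*$ gives the other.

For $P=(0,\tau_0)$, define
\[
\mathcal M_P=\{a\in\cO_PM:\ a\in L_\fd^+\text{ for every slanted }\fd\text{ through }P\}.
\]
By \eqref{plus}, $S_+^*\mathcal M_{S_+P}=\mathcal M_P$. By the two cases, there is $0\ne D_2\in\cA$ with $\mathcal M_P\subset D_2^{-1}\cO_PL$ for all $P$. Let $N$ be the set of $a\in M\cap D_2^{-1}L$ that lie in $L_\fd^+$ for every slanted $\fd$. It is finitely generated. Only finitely many prime divisors of $\cA$ impose a condition, and they are smooth. So flatness of $\cO_P$ over $\cA$ gives $\cO_PN=\mathcal M_P$. Finally, any $a\in M$ enters $\mathcal M_P$ after multiplication by equations of slanted divisors. These are not in $\fm$, so $N_\fm=M_\fm$.
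\end{proof}

\begin{proof}[Proof of Theorem \ref{modular}]
By the Artin--Rees lemma, there is $n$ with $M^\natural\cap\fm^nM_\fm\subset\fm M^\natural$. Let $E'$ be the image of $N$ in $M_\fm/\fm^nM_\fm$, that is, $N/\fm^nN$ modulo $\C[q^{\pm1}]$-torsion. Let $E$ be the intersection of $E'$ with the image of $M^\natural$. Then $E'$ is a free $\C[q^{\pm1}]$-module of finite rank, $E$ is a direct summand, and $\lambda$ is defined on $E$.

Since $S_+$ preserves the locus $y=0$, Proposition~\ref{lattice} shows that $S_+^*$ acts on $E'$ by a matrix that is holomorphic and invertible on $\C_+$. Fix a rational $\alpha>0$. By Proposition~\ref{recip}(c), if all charges of $k$ are large, then near $\alpha$
\begin{equation}\label{nat}
S_+^*Z_k=\sum_{l\ \mathrm{natural}}w_l(y,\tau)Z_l .
\end{equation}
These $Z_k$ generate $M^\natural$. So $E$ is preserved near $\alpha$, and hence everywhere. Choose a basis of $E$. Let $w(\tau)$ be the matrix of $S_+^*$ in this basis, and let $\Psi$ be the image of the basis under $\lambda$. Then $\Phi$ is a $\C(q)$-combination of the entries of $\Psi$. The three-term relation in \eqref{three} follows from Proposition~\ref{recip}(e).

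To prove \eqref{equivariance}, put $y=(s,\dots,s)$ in the identity of series given by \eqref{nat} and Proposition~\ref{recip}(d). By Lemmas~\ref{terms} and~\ref{natural}, both sides are holomorphic in $s$ and smooth in real $\tau$, on a range $|\Re(s)|<1$, $\Im(s)>C$ that is independent of $\tau$ near $\alpha$. So the identity holds for all real $\tau$ near $\alpha$, and we may take Taylor series at $\alpha$. Each Taylor coefficient of a natural $Z_l$ is a polynomial in $\e(s)$. We may therefore continue each coefficient to $s=0$. This gives \eqref{equivariance} as an identity of Laurent series. By the Euclidean algorithm, a pole of $\Psi$ at one root of unity would now force a pole at all of them. An element of $\cH_\C$ has only finitely many poles, so $\Psi$ has none.

It remains to bound $w$. On $|\tau|\ge1$, $|\arg\tau|\le3\pi/4$, its entries are fixed $\C(q)$-combinations of Taylor coefficients at $y=0$ of the functions in Proposition~\ref{recip}(b). The maximum principle removes the denominators, so $\|w\|\le e^{C|\tau|}$ in a slightly smaller sector. The three-term relation gives $|\det w(j)|\ge e^{-Cj}$ for positive integers $j$. Harnack's inequality for $\log|\det w|$, applied at scale $|\tau|$, extends this lower bound to $\Re(\tau)\ge0$. This bounds $w^{-1}$. The bounds at $\tau=0$ follow by symmetry, since $w(\tau)^{-1}$ is the matrix of $S_-^*$ at $-1/\tau$.
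\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{s3}

\begin{lemma}\label{periodic}
Let $u,v$ be holomorphic and of exponential type on a right half-plane, with $v\ne0$. If $u/v$ has period $n>0$, then it is a rational function of $\e(\tau/n)$.
\end{lemma}

\begin{proof}
The quotient is a meromorphic function of $\e(\tau/n)\in\C^*$, which we may assume is not constant. Fix $c\in\C$. By the Phragm\'en--Lindel\"of principle, $|(u-cv)(T)|\ge e^{-CT}$ for arbitrarily large $T>0$. By Jensen's formula, $u-cv$ then has $O(T)$ zeros in $|\tau-T|\le T/4$. Each $c$-point in $\C^*$ contributes at least $T/(4n)$ of them when $T$ is large. So every value is taken finitely often, and Picard's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Exterior powers of $w$ are period cocycles, so we may assume that $\mathbf A$ and $\mathbf B$ are lines. On $\C\setminus\R$, put $P(\tau)=w(-1/\tau)w(\tau)$. Using \eqref{three} at $\tau$ and at $-1/(\tau+1)$, we find
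\begin{equation}\label{P}
P(\tau+1)=P(\tau),\qquad P(-1/\tau)w(\tau)=w(\tau)P(\tau).
\end{equation}
The hypothesis says that $P\mathbf B=\mathbf A$. We will use repeatedly that the orbits in $\R$ of the maps $\tau\mapsto\tau\pm1$ and $\tau\mapsto-1/\tau$ (for $\tau\ne0$) are dense.

\emph{Step 1: blocks.} For $\alpha\in\R$, let $\mathcal K_\alpha$ be the field of meromorphic germs at $\alpha$. Let $f$ be a pair of non-zero meromorphic functions on small upper and lower half-discs at $\alpha$. We call
\[
\{u\in\mathcal K_\alpha^r:\ f^{-1}Pu\in\mathcal K_\alpha^r\}
\]
a \emph{block} at $\alpha$ if it is non-zero. The line $\mathbf B$ lies in a block.

Distinct blocks are linearly independent. Suppose that $u_1+\dots+u_k=0$ is a shortest relation, with $u_i$ in the block of $f_i$. The vectors $f_i^{-1}Pu_i\in\mathcal K_\alpha^r$ have rank $k-1$, so they satisfy a unique relation up to a scalar, and it is defined over $\mathcal K_\alpha$. But $(f_i)$ is a relation on each half-disc. Hence $f_1/f_2\in\mathcal K_\alpha$, and the first two blocks coincide.

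A block at $\alpha$ restricts into a block at each nearby point. So the total dimension of the blocks is lower semicontinuous in $\alpha$. By \eqref{P} it is constant on orbits, and therefore constant. The number of blocks is then upper semicontinuous, and so it is constant too. Thus each block continues meromorphically along all of $\R$. We obtain a finite set of blocks, which is permuted by translation. Let $n$ be a common period. The set is also permuted by the map $U\mapsto U'$, where
\begin{equation}\label{prime}
w(\tau)U(\tau)=U'(-1/\tau)\qquad(\tau>0).
\end{equation}

As $U'$ has a meromorphic basis near $0$, equation \eqref{prime} gives a basis of $U$ of exponential type on a right half-plane. By Lemma~\ref{periodic}, the ratios of the Pl\"ucker coordinates of $U$ are rational in $\e(\tau/n)$. So each block has a basis of Laurent polynomials in $\e(\tau/n)$ that has full rank at every $\tau\in\C$. In these bases, $w:U\to U'$ is a matrix $w_U$ that is holomorphic and invertible on $\C_+$, and that satisfies the bounds in \eqref{three}.

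\emph{Step 2: crossing the cut.} The matrix of $P:U\to U''$ is $p_U(\tau)=w_{U'}(-1/\tau)w_U(\tau)$. Near each real point it is a scalar $f$ times a meromorphic matrix. Hence $p_U\otimes(p_U^{\,t})^{-1}$ and its inverse are meromorphic on $\C$. Their poles, for all $U$ together, form a locally finite subset of $\R$. By \eqref{P}, this set is a union of orbits, so it is empty. Since $w_U(\tau)=w_{U'}(-1/\tau)^{-1}p_U(\tau)$, the matrix
\[
\mathsf W=w_U\otimes(w_U^{\,t})^{-1}
\]
is holomorphic and invertible on all of $\C^*$.

\emph{Step 3: factorization.} By the Birkhoff--Grothendieck theorem,
\[
\mathsf W(\tau)=B_\infty(-1/\tau)\,\Delta(\tau)\,B_0(\tau)^{-1},
\]
where $B_0,B_\infty$ are entire and invertible, and $\Delta$ is diagonal with powers of $\tau$ as entries. For each $m$, the entire vectors $u$ with $\mathsf Wu=O(\tau^m)$ at $\infty$ form a finite-dimensional space. For large $m$, it contains the columns of $B_0$.

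This space is stable under $u(\tau)\mapsto u(\tau+n)$. Indeed, $w(\tau)w(\tau+1)^{-1}=w(\tau/(1+\tau))$ is holomorphic at $\infty$, and hence so is $\mathsf W(\tau)\mathsf W(\tau+n)^{-1}$. So each $u$ satisfies a recurrence with constant coefficients. It is therefore a finite sum $\sum\tau^je^{\beta\tau}u_{j,\beta}(\tau)$, with $u_{j,\beta}$ entire of period $n$. Each $u_{j,\beta}$ is a combination of translates of $u$ with exponential polynomial coefficients. Since $u=\mathsf W^{-1}O(\tau^m)$ has exponential type on the right half-plane, the $u_{j,\beta}$ are Laurent polynomials in $\e(\tau/n)$. Thus $B_0$ is a matrix of exponential polynomials.

The same argument applies to $B_\infty$, because $w(\tau)^{-1}w(\tau/(1+\tau))=w(\tau+1)^{-1}$ is holomorphic at $0$. So the entries of $\mathsf W$, and hence the ratios of the entries of $w_U$, lie in the stated field. Take $U$ to be the block containing $\mathbf B$. Then $V(\tau)=w(-1/\tau)\mathbf B(\tq)$ is defined over that field.
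\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2} and Corollary \ref{cor}}\label{s4}

We begin with the step that uses integrality. Put $q=e^h=1+u$, and let $\mathcal F\subset\C((u))$ be the fraction field of $\C\otimes\Z[[u]]$. It contains the expansions at $q=1$ of all elements of $\cH_\C$.

\begin{lemma}\label{padic}
The series $h^je^{\beta h}$, with $j\ge0$ and $\beta$ in a set of representatives of $\C/\Z$, are linearly independent over $\mathcal F$.
\end{lemma}

\begin{proof}
Take a relation $\sum p_\beta(h)e^{\beta h}=0$, with $p_\beta\in\mathcal F[h]$, that has the fewest terms and then the least total degree. Normalize it so that $p_{\beta_1}$ is monic. Applying $d/dh-\beta_1$ gives a smaller relation, which must be trivial. Comparing the top coefficients, we find that $h\in\mathcal F$, or $e^{\beta h}\in\mathcal F$ for some $\beta\notin\Z$.

Such an equation involves finitely many complex constants. Embed the field they generate in a finite extension $L$ of some $\Q_p$. In the second case we can arrange that $\beta\notin\Z_p$. For rational $\beta$, take $p$ in its denominator. For algebraic irrational $\beta$, take $p$ not split completely in $\Q(\beta)$. For transcendental $\beta$, there is no constraint.

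By Weierstrass preparation, our element of $\mathcal F$ becomes a constant times a unit of $\cO_L[[u]]$ times a quotient of distinguished polynomials. It cannot be $\log(1+u)$, which has infinitely many zeros in the open unit disc. If it is $(1+u)^\beta$, then its logarithmic derivative has no poles in that disc, so $(1+u)^\beta\in\cO_L[[u]]$. It then gives an endomorphism of the formal multiplicative group over $\cO_L$. This forces $\beta\in\Z_p$, a contradiction.
\end{proof}

Now let $w$ and $\Psi$ be as in Theorem~\ref{modular}. Put $X=1/\tau$ and $\xi=ip/2\pi$, so that $x=iX/2\pi$, $px=\xi X$ and $\tq=\e(-X)$. In the $\xi$-plane, descending paths end with a horizontal ray going right. By \eqref{equivariance} at $\alpha=1$, the expansion $\hat\Psi$ at $q=1$ satisfies
\begin{equation}\label{diff}
\hat\Psi(X+1)=w(1+1/X)\hat\Psi(X).
\end{equation}
We treat this difference equation by the standard method of \cite{e}. Let $g$ be the Borel transform of $\hat\Psi$, which converges by Lemma~\ref{terms}. Let $k$ be the Borel transform of $w(1+1/X)$, which is entire of exponential type. Then
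\[
\bigl(e^{-\xi}-w(1)\bigr)g(\xi)=k(\xi)\Psi(1)+\int_0^\xi k(\xi-\eta)g(\eta)\,d\eta .
\]
Let $\Sigma$ consist of $2\pi i\Z$ and the zeros of $\det(e^{-\xi}-w(1))$. It is a finite union of cosets of $2\pi i\Z$. As $w(1)$ is invertible, $(e^{-\xi}-w(1))^{-1}$ is bounded at distance at least $\varepsilon$ from $\Sigma$. So this Volterra equation continues $g$ along every path that keeps this distance after an initial segment. Gronwall's inequality gives
\begin{equation}\label{gron}
|g(\xi)|\le Ce^{C\ell},
\end{equation}
where $\ell$ is the length travelled, and $C$ depends only on $\varepsilon$ and the initial segment.

Write $\mathbf S_\gamma(X)=\Psi(1)+\int_\gamma e^{-\xi X}g(\xi)\,d\xi$. Multiplying a formal series by a convergent one corresponds to convolution with an entire function. By Fubini's theorem, it commutes with summation along $\gamma$. So $\mathbf S_\gamma$ satisfies \eqref{diff}, as well as every linear relation with convergent coefficients that $\hat\Psi$ satisfies.

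If $\gamma$ goes right, then by \eqref{three} the vector $w(\tau)\mathbf S_\gamma$ is $1$-periodic in $X$. It has exponential type on a right half-plane, so it is a vector $a_\gamma(\tq)$ of Laurent polynomials. Similarly, if $\gamma$ goes left, then $w(-1/\tau)^{-1}\mathbf S_\gamma$ is a vector $b_\gamma(\tq)$ of Laurent polynomials. Let $\mathbf A$ and $\mathbf B$ be the $\C(q)$-spans of the $a_\gamma$ and of the $b_\gamma$. Let $\mathbf U\subset\C(q)^r$ be the smallest subspace whose formal span contains $\hat\Psi$.

\begin{proposition}\label{complete}
We have $w(\tau)^{-1}\mathbf A(\tq)=\mathbf U(q)$. That is, the sums $\mathbf S_\gamma$ along descending paths span $\mathbf U$.
\end{proposition}

\begin{proof}
Put $V=w(\tau)^{-1}\mathbf A(\tq)$. We first check the hypothesis of Theorem~\ref{rigid}. The set $\Sigma$ lies in a vertical strip. By \eqref{gron}, we can rotate the tail of any path outside this strip until it points down. This continues $\mathbf S_\gamma$ to large $\Im(X)$.

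Let $\gamma$ have its tail on the left of the strip. Let $\gamma_j$ follow $\gamma$ down to depth about $j$, cross the strip at a fixed distance from $\Sigma$, and go down on the right. By \eqref{gron}, $\mathbf S_{\gamma_j}(X)\to\mathbf S_\gamma(X)$ when $\Im(X)$ is large. Hence $w(-1/\tau)\mathbf B(\tq)\subset V$ for $\Im(X)>0$. Exchanging the two sides gives equality. Tails that point up give the other half-plane. So Theorem~\ref{rigid} applies to $V$.

We know that $V\subset\mathbf U$. Suppose that the inclusion is strict. Number the entries so that $\Psi_1,\dots,\Psi_m$ is a basis of their $\C(q)$-span. Then $\mathbf U$ projects isomorphically onto the first $m$ coordinates. So $V$ is annihilated by a non-zero row vector supported on these coordinates, of the form
\[
\sum_\beta e^{\beta X}\rho_\beta(\tau),
\]
where the sum is finite and the entries of each $\rho_\beta$ are exponential polynomials in $\tau$. Apply it to $\mathbf S_\gamma$, with $\gamma$ a straight ray close to $\R_{>0}$. This vector is asymptotic to $\hat\Psi$ in a sector. Choose a direction in the sector along which the numbers $\Re(\beta X)$ are distinct. The dominant term gives $\rho_\beta\hat\Psi=0$ for some $\rho_\beta\ne0$. By Lemma~\ref{padic}, this splits into relations over $\C[q^{\pm1}]$ among $\Psi_1,\dots,\Psi_m$, not all trivial. This is a contradiction.
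\end{proof}

To obtain \eqref{formula} for every value of $\tq$, including $\tq=1$, we need one more fact. Fix a small angle $\theta$ such that the rays $\omega+e^{i\theta}\R_{\ge0}$, $\omega\in\Sigma$, are disjoint. A \emph{Hankel integral at $\omega$} is an integral $H(X)=\int e^{-\xi X}\phi(\xi)\,d\xi$ around the ray from $\omega$. Here $\phi$ is holomorphic in a slit neighborhood of the ray, has at most exponential growth, and continues across the open ray from each side.

\begin{lemma}\label{hankel}
Let $H_\omega$ be Hankel integrals at points $\omega\in\Sigma$ that are distinct modulo $2\pi i$, and let $\Re(X_0)$ be large. Then
\[
\sum_{N\ge0}\sum_\omega H_\omega(X_0+N)z^N
\]
continues to the complement of the disjoint spirals $\exp(\omega+e^{i\theta}\R_{\ge0})$ with $H_\omega\ne0$. It is singular at $e^\omega$ whenever $H_\omega\ne0$.
\end{lemma}

\begin{proof}
The contribution of $\omega$ is $\int e^{-\xi X_0}\phi(\xi)(1-ze^{-\xi})^{-1}d\xi$. This is holomorphic off its spiral. Near $e^\omega$, it differs from $\pm2\pi i\,z^{-X_0}\phi(\log z)$ by a holomorphic function. If $\phi$ is holomorphic at $\omega$, then its two boundary values agree along the whole ray, and $H_\omega=0$.
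\end{proof}

Up to homotopy, a descending path is the ray from $0$ followed by finitely many loops around the rays. So $\mathbf S_\gamma$ is a finite sum of Hankel integrals. The ray itself gives one at $0$, with $\phi=\pm(\Psi(1)/\xi+g\log\xi)/2\pi i$. Each of the others is a difference of two sums $\mathbf S_{\gamma'}$. Multiplication by $\tq^{\,j}$ moves a Hankel integral from $\omega$ to $\omega+2\pi ij$.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{knots} and Theorem~\ref{modular}, $\Phi=\rho(q)\Psi$ for a row vector $\rho$ of rational functions. So $G$ is obtained from $g$ by differentiation and by convolution with entire functions of exponential type. Part (1) follows from \eqref{gron}, with $\mathcal N=-2\pi i\Sigma$. Also $S_\gamma=\rho(q)\mathbf S_\gamma$.

Let $\mathcal V\subset\C[\tq^{\pm1}]^r$ be the submodule generated by the $a_\gamma$. We claim that it is a direct summand. Suppose that $a\in\mathcal V$ vanishes at $\tq=\zeta=\e(-X_0)$. Modulo $(\tq-\zeta)w^{-1}\mathcal V$, the vector $w^{-1}a$ is a sum of Hankel integrals $H_\omega\in w^{-1}\mathcal V$, at points that are distinct modulo $2\pi i$. This sum vanishes on $X_0+\N$, so every $H_\omega$ is zero by Lemma~\ref{hankel}. Thus $a\in(\tq-\zeta)\mathcal V$, which proves the claim.

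Consequently, there are descending paths $\gamma_1,\dots,\gamma_s$ and rows $\ell_1,\dots,\ell_s$ of Laurent polynomials such that $a=\sum_j(\ell_ja)\,a_{\gamma_j}$ for all $a\in\mathbf A$. By Proposition~\ref{complete} and \eqref{equivariance} at $\alpha=1$, the expansion $\hat\Psi$ lies in the formal span of $\mathbf A$. Put $c_j=\ell_j\Psi$. These are elements of $\cH_\C$ with no poles at roots of unity. The identity $\Psi=\sum_jc_ja_{\gamma_j}$ holds for the expansions at $q=1$, so it holds in $\cH_\C^r$. At any rational $\alpha>0$, equation \eqref{equivariance} now gives
\[
\Psi(q)=w(\tau)^{-1}\Psi(\tq)=\sum_jc_j(\tq)\,w(\tau)^{-1}a_{\gamma_j}(\tq)=\sum_jc_j(\tq)\,\mathbf S_{\gamma_j}(1/\tau)
\]
to all orders. For small $\alpha$, the Laplace integrals converge and $\rho$ is regular. Multiplying by $\rho(q)$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write the given elements as $\rho_i(q)\Psi$. If they are linearly independent over $\C(q)$, then so are the restrictions of the $\rho_i$ to $\mathbf U$. Suppose that $\sum u_i(\tau)\rho_i\hat\Psi=0$ with $u_i$ convergent. Then $\sum u_i\rho_i$ annihilates every $\mathbf S_\gamma$. By Proposition~\ref{complete}, it annihilates $\mathbf U$, so all $u_i$ vanish. For algebraic independence, apply this to monomials in the given elements.
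\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem~\ref{main}(2), for large $N$ the number $\Phi(\zeta_N)$ is a fixed finite sum of Hankel integrals evaluated at $X=N$. They are based at $0$ and at singularities of branches of $G$. Group them modulo $2\pi i$ and apply Lemma~\ref{hankel}. The spirals move outwards, so the singularities on the circle of convergence are among the points $e^\omega=e^{ip/2\pi}$. The volume conjecture makes the radius of convergence equal to $e^{-\operatorname{Vol}(S^3\setminus K)/2\pi}<1$. This gives the last assertion.
\end{proof}

\section{Concluding Remarks}\label{s5}

We have not identified the weights $c_j$, or the set $\mathcal N$, in geometric terms. The conjectures of \cite{g,ggmw} suggest that the singularities are Chern--Simons values, and that the $c_j(1)$ can be chosen rational. Our proof uses the injectivity theorem of \cite{h1}, so it does not give the analytic proof of that theorem requested in \cite[Problem 3]{cg}. For this, one would need to read the weights from the Stokes constants of $G$, as the strange identities do for the torus knots in \cite{cfgow}.

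Sections~\ref{s3} and~\ref{s4} use only the conclusion of Theorem~\ref{modular}, the integrality of the Habiro ring and the Gevrey bound. Theorem~\ref{main} would therefore hold for every integral homology sphere whose unified WRT invariant lies in $\Hh$. Is this true of all of them?

\end{document}
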